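\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\H{{\mathcal H}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\P{{\mathcal P}}
\def\R{{\mathcal R}}
\def\T{{\mathcal T}}
\def\e{\varepsilon}
\def\f{\varphi}
\def\Ad{{\rm Ad}\,}
\def\id{{\rm id}}
\def\diffs{{\rm Diff}(S^1)}
\def\udiff{\overline{{\rm Diff}(S^1)}}
\def\diffc{{\rm Diff}_c(\RR)}
\def\<{\langle}
\def\>{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Absence of limit cycles and existence of the stress-energy tensor
in two-dimensional quantum field theory}
\author{Claude}
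\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A quantum field theory on a limit cycle of the renormalization group is invariant under
one dilation, but not under all of them. We determine when a two-dimensional Haag dual net
which is invariant under one dilation is conformal. This happens if and only if, in each
lightlike direction, some nonzero bounded operator translates the observables of a right
wedge and commutes with those of a left wedge.

We show that such operators exist in every net with the split property and finite
two-interval index. Hence these nets have no limit cycles, and a single dilation forces
two commuting Virasoro symmetries. We assume neither a stress-energy tensor, nor Lorentz
covariance, nor asymptotic completeness, nor any condition on scaling dimensions or on
the growth of the density of states.
\end{abstract}

\section{Introduction}

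The behaviour of a quantum field theory at very short or very long distances is usually
described by a fixed point of the renormalization group, and such a point is expected to be
a conformal field theory. Wilson pointed out another possibility: the flow may approach a
limit cycle, where only a discrete group of dilations survives \cite{Wilson}.
In two dimensions, physicists exclude both limit cycles and nonconformal fixed points by the
arguments of Zamolodchikov and Polchinski \cite{Zam,Pol}, and then obtain the Virasoro algebra
from the theorem of L\"uscher and Mack \cite{LM}. These arguments start from a pointlike
stress-energy tensor with suitable scaling properties; see \cite{Nak15} for a review.
The recent work on four dimensions also starts from such a field \cite{OpenAI,Nak26}.

In the algebraic approach no stress-energy tensor is given, and its existence is itself a
problem. The split property provides local unitaries which implement translations in
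bounded regions \cite{BDL}, but there are split M\"obius covariant nets without a
stress-energy tensor \cite{GLW,Koester}. It has been conjectured that Noether currents exist
when there are no violations of Haag duality in regions of nontrivial topology \cite{BCM};
see also \cite{HO}. In two dimensions such violations are measured by the two-interval
index \cite{KLM,KL}, and the value one is the counterpart of modular invariance \cite{BCKLM}.

Several steps towards symmetry enhancement are known. On a lightray, dilation covariance and
the Bisognano-Wichmann property imply M\"obius covariance \cite{GLW}. In two dimensions,
Tanimoto reached this conclusion under asymptotic completeness for massless waves, a condition
which only chiral theories can then satisfy \cite{Tanimoto}. Morinelli and Tanimoto treated
nonchiral nets, assuming that the dilations form the modular group of the lightcone, together
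with a modular covariance or strong additivity condition \cite{MT}. These results need the
continuous dilation group and do not produce a Virasoro algebra. On the circle, Weiner showed
that completely rational M\"obius covariant nets are covariant under piecewise M\"obius
transformations, and suggested that they should be diffeomorphism covariant \cite{Weiner}.

In this paper we give a necessary and sufficient condition for a Haag dual net with one
dilation to be covariant under the full conformal group (Theorem \ref{main}). It asks for
nonzero \emph{partial translations}, which translate a right wedge and leave a left wedge
alone. We verify it for all split nets with finite two-interval index
(Corollary \ref{no-cycles}). The net need not be chiral, and its chiral components need not
be rational.

We rely on the main idea of \cite{Tanimoto}, which builds on \cite{Buchholz,BF}. Limits
along one lightlike direction stay in a wedge algebra, where the vacuum is separating, and
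so they are conditional expectations onto a chiral component. In \cite{Tanimoto} these maps are
applied to observables in order to compute the S-matrix. We apply them to partial
translations. The result is a chiral operator which still translates \emph{all} observables
of a right wedge. Thus the chiral component carries the whole lightlike momentum, and we can
construct the stress-energy tensor inside it. The partial translations themselves arise as
Connes cocycles between two conditional expectations.

The plan of the paper is the following. Section \ref{prelim} fixes the setting.
In Section \ref{existence} we construct partial translations, and in Section \ref{chiral}
we project them onto the chiral components. In Section \ref{diffeo} we prove that these
components are diffeomorphism covariant. In Section \ref{full} the symmetry is extended to
the whole net. Section \ref{concluding} discusses the hypotheses and a remaining problem.
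The facts from modular theory which we use are collected in the Appendix.

\section{Preliminaries}\label{prelim}
\subsection{Nets on the Minkowski space}

We write points of $\RR^2$ as $a=(a_+,a_-)$, where $a_\pm=a_1\pm a_0$. The relation
$a\prec b$ means that $a_+<b_+$ and $a_-<b_-$, so that $b$ is spacelike to the right of $a$.
We have right wedges $W(a)=\{b: a\prec b\}$, left wedges $W'(a)=\{b:b\prec a\}$, and double
cones $O(a,b)=W(a)\cap W'(b)$. Double cones are the products $I\times J$ of bounded
open intervals.

A {\bf Haag dual net} $\A$ consists of von Neumann algebras $\A(O)$, indexed by double cones
and acting on a separable Hilbert space $\H$, with the following properties.
\begin{enumerate}
\item[(1)] {\bf Isotony and locality.} $\A(O)$ increases with $O$, and algebras of spacelike
separated double cones commute.
\item[(2)] {\bf Covariance and positivity of energy.} There is a unitary representation
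$T(a)=e^{i(a_+P_+-a_-P_-)}$ with $P_\pm\ge0$ such that $\alpha_a:=\Ad T(a)$ maps $\A(O)$
onto $\A(O+a)$.
\item[(3)] {\bf Vacuum.} The $T$-invariant vectors are the multiples of a unit vector
$\Omega$, which is cyclic for each $\A(O)$.
\item[(4)] {\bf Haag duality.} Let $\A(W)$ be generated by the $\A(O)$ with $O\subset W$, and
put $\M(a):=\A(W(a))$. Then $\A(W'(a))=\M(a)'$ and $\A(O(a,b))=\M(a)\cap\M(b)'$.
\end{enumerate}
We set $\omega=\<\Omega,\cdot\,\Omega\>$, $T_+(t)=T(t,0)$ and $T_-(t)=T(0,t)$.
Let $\Delta_a$ be the modular operator of $(\M(a),\Omega)$ and $\Delta=\Delta_0$.
By Borchers' theorem \cite{Borchers},
\begin{equation}\label{boost}
\Delta^{it}T(a_+,a_-)\Delta^{-it}=T(e^{-2\pi t}a_+,e^{2\pi t}a_-).
\end{equation}
Therefore $\Delta^{it}$ acts as a Lorentz boost on wedge algebras, and by (4) on all $\A(O)$.

We call $\A$ {\bf discretely scale invariant} if there are a number $\lambda>1$ and a
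unitary $D$ with
\[
D\Omega=\Omega,\qquad DT(a)D^*=T(\lambda a),\qquad D\A(O)D^*=\A(\lambda O).
\]
Since $D$ preserves $\M(0)$ and $\Omega$, it commutes with $\Delta^{it}$.

Let $\diffs$ be the group of orientation preserving diffeomorphisms of
$S^1=\RR\cup\{\infty\}$. Its universal cover $\udiff$ acts on the universal cover of $S^1$,
one sheet of which we identify with $\RR$. It contains the group $\diffc$ of compactly
supported diffeomorphisms, the translations $\tau_t$ and the dilations $\delta_s(x)=e^sx$.

\begin{definition}\label{conformal}
The net $\A$ is {\bf conformal} if there are two commuting, strongly continuous projective
unitary representations $U_\pm$ of $\udiff$ on $\H$ with the following properties.
\begin{itemize}
\item On the universal cover of the M\"obius group they are unitary representations fixing
$\Omega$, and $U_\pm(\tau_t)=T_\pm(t)$.
\item If $\gamma(\bar I)\subset\RR$, then $\Ad U_+(\gamma)$ maps $\A(I\times J)$ onto
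$\A(\gamma I\times J)$. It acts trivially on $\A(I\times J)$ if $\gamma|_I=\id$.
The same holds for $U_-$ and $J$.
\end{itemize}
\end{definition}
By the spin-statistics theorem, such a net extends to the Einstein cylinder; see
\cite{KL} and \cite[Appendix A]{MT}.

\subsection{Partial translations and the two-interval index}

\begin{definition}
A bounded operator $v$ is a {\bf partial translation by $a$} if, for some $p\prec q$,
\[
v\in\M(p)\qquad\mbox{and}\qquad vy=\alpha_a(y)v\quad\mbox{for all }y\in\M(q).
\]
The net {\bf has partial translations} if there are nonzero partial translations by $(t,0)$
and by $(0,t')$ for some $t,t'\neq0$.
\end{definition}
The operator $T(-a)v$ commutes with $\M(q)$ and translates $\M(p)'$ by $-a$.
Hence this property, like (1)--(4), is preserved when the net is reflected in space.
The reflection exchanges the two lightlike directions, so it suffices to treat the
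``$+$'' direction.

The net is {\bf split} if there is a type I factor between $\A(O_1)$ and $\A(O_2)$ whenever
$\bar O_1\subset O_2$. For $o\prec p\prec q\prec r$ consider the inclusion
\begin{equation}\label{two}
\A(O(p,q))\vee\A(O(o,r))'\ \subset\ \bigl(\A(O(o,p))\vee\A(O(q,r))\bigr)'.
\end{equation}
We say that $\A$ has {\bf finite two-interval index} if there is $\mu<\infty$ such that every
inclusion (\ref{two}) admits a conditional expectation $E$ with $E(x)\ge\mu^{-1}x$ for
$x\ge0$. For factors this is a bound on the Jones index, as in \cite{KLM,KL}.
The case $\mu=1$ is Haag duality for pairs of double cones.

\subsection{Nets on the circle}

We use the standard notion of a M\"obius covariant net $\B_0$ on $S^1$, with vacuum $\Omega$
and representation $U_0$. Such a net has the Reeh-Schlieder property, is additive and
irreducible, and satisfies $\B_0(K)'=\B_0(K')$. Its local algebras are type III factors unless
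the net is trivial \cite{GF,FJ}. It is {\bf diffeomorphism covariant} if $U_0$ extends to a
strongly continuous projective representation $V$ of $\diffs$ such that $\Ad V(\gamma)$ maps
$\B_0(K)$ onto $\B_0(\gamma K)$ and is trivial on $\B_0(K)$ when $\gamma|_K=\id$.
We need two known results.

\begin{theorem}[{\cite[Theorem 1.4]{GLW}}]\label{glw}
Consider a local net on $\RR$, covariant under translations and dilations, with an invariant
vector $\Omega$ which is cyclic and separating for each interval. If the modular group of the
algebra of $(0,\infty)$ is given by $\delta_{-2\pi t}$, then the net extends to a M\"obius
covariant net on $S^1$.
\end{theorem}

\begin{theorem}[\cite{DFK,Henriques}; see {\cite[Section 2.1]{Gui}}]\label{dfk}
Let $\pi=\{\pi_K\}$ be a locally normal representation of a diffeomorphism covariant net
$\B_0$ on $S^1$. There is a strongly continuous projective representation $U_\pi$ of $\udiff$
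such that $U_\pi(\gamma)=\pi_K(V(\gamma))$ whenever $\gamma$ is the canonical lift of a
diffeomorphism supported in $K$. It takes values in the von Neumann algebra generated by $\pi$,
and $\Ad U_\pi(\gamma)\circ\pi_K=\pi_{\gamma K}\circ\Ad V(\gamma)$.
\end{theorem}

\section{Existence of partial translations}\label{existence}

In this section $\A$ is a Haag dual net. Scale invariance is not assumed.

\subsection{Split nets with finite index}

\begin{lemma}\label{expect}
Let $\A$ be split with finite two-interval index. For $p\prec q\prec r$ there is a faithful
normal conditional expectation from $\M(p)\cap\A(O(q,r))'$ onto $\M(r)$.
\end{lemma}
\begin{proof}
Let $\N_n\subset\P_n$ be the inclusion (\ref{two}) with $o=o_n:=p-(n,n)$, and let $E_n$ be its
expectation. The algebras $\P_n$ decrease to $\P:=\M(p)\cap\A(O(q,r))'$.
A type I factor between $\A(O(p,q))$ and $\A(O(o_1,r))$ identifies $\N_n$ with
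$\A(O(p,q))\otimes\A(O(o_n,r))'$ for all $n$. Hence $\N_n$ decreases to
$\N\simeq\A(O(p,q))\otimes\M(r)$.

A pointwise weak limit point of $E_n|_\P$ is a conditional expectation $E$ from $\P$ onto $\N$
with $E(x)\ge\mu^{-1}x$ for $x\ge0$. By Lemma \ref{normal} there is also a faithful normal one.
We compose it with $\omega\otimes\id$.
\end{proof}

\begin{theorem}\label{partial}
A split Haag dual net with finite two-interval index has partial translations.
\end{theorem}
\begin{proof}
Put $q=(2,2)$, $r=(3,3)$, $s=(6,6)$, $a=(1,0)$ and $O=O(q,r)$. By the split property there is a
unitary $w\in\A(O(0,s))$ with $\Ad w=\alpha_a$ on $\A(O)$ \cite{BDL}. Then $\Ad w$ maps
$\P:=\M(0)\cap\A(O)'$ onto $\P_a:=\M(0)\cap\A(O+a)'$ and is trivial on $\M(s)$.

Lemma \ref{expect} gives expectations $E:\P\to\M(r)$ and $E_a:\P_a\to\M(r+a)$.
Consider the faithful normal states
\[
\f=\omega\circ E,\qquad \f_a=\omega\circ E_a\circ\Ad w
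\]
on $\P$. Fix $t\ne0$, and choose $c\succ s$ such that
$\Ad\Delta_{r+a}^{it}(\M(c))\subset\M(s)$. By Theorem \ref{takesaki}, for $y\in\M(c)$,
\[
\sigma^\f_t(y)=\Ad\Delta_r^{it}(y),\qquad
\sigma^{\f_a}_t(y)=w^*\,\Ad\Delta_{r+a}^{it}(wyw^*)\,w=\Ad\Delta_{r+a}^{it}(y).
\]
The Connes cocycle $u\in\P\subset\M(0)$ satisfies $\sigma_t^{\f_a}=\Ad u\circ\sigma_t^\f$.
Thus on the right wedge algebra $\Ad\Delta_r^{it}(\M(c))$ it acts in the same way as
\[
\Delta_{r+a}^{it}\Delta_r^{-it}=T(a)\Delta_r^{it}T(-a)\Delta_r^{-it}=T_+(1-e^{-2\pi t}),
\]
where we used (\ref{boost}). The choice $a=(0,1)$ gives the other direction.
\end{proof}

\subsection{Conformal nets}

\begin{proposition}\label{necessary}
A conformal Haag dual net has partial translations.
\end{proposition}
\begin{proof}
Let $\chi$ be smooth and nondecreasing, with $\chi(x)=0$ for $x\le1$ and $\chi(x)=1$ for
$x\ge2$. For $a>0$ put $\beta_n(x)=x+a\chi(2^{-n}x)$ and
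$\gamma_n=\beta_{n+1}^{-1}\beta_n\in\diffc$. Conjugation by a dilation transforms $\gamma_n$
into $\kappa_\e$ with $\e=2^{-n}a$, where $\e\mapsto\kappa_\e$ is a fixed smooth curve in
$\diffc$ with $\kappa_0=\id$.

On the cyclic subspace of $\Omega$, $U_+$ is trivial or a vacuum representation of the Virasoro
group, and $\Omega$ is a smooth vector \cite{GW}, \cite[Appendix]{Carpi}. Since dilations fix
$\Omega$, we can choose the phases so that $\|U_+(\gamma_n)\Omega-\Omega\|\le C2^{-n}a$ for
$a\le1$. The unitaries $u_n=U_+(\gamma_n)\cdots U_+(\gamma_0)$ then satisfy
$|\omega(u_n)-1|\le2Ca$. They represent $\beta_{n+1}^{-1}\beta_0$, which is the identity on
$(-\infty,1)$ and equals $\tau_a$ on $(2,2^{n+1}-a)$. If $2Ca<1$, any weak limit point of
$u_n$ is a nonzero partial translation by $(a,0)$.
\end{proof}

\section{Chiral components given through conditional expectations}\label{chiral}

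From now on $\A$ is a discretely scale invariant Haag dual net.

\subsection{The chiral net}

Let $Z=D^{-1}\Delta^{it_0}$ with $e^{-2\pi t_0}=\lambda$. This unitary fixes $\Omega$, commutes
with $T_+$ and $\Delta^{it}$, and implements the map
$(a_+,a_-)\mapsto(a_+,\lambda^{-2}a_-)$. Let $e$ be the projection onto the space $\H_+$ of
$Z$-invariant vectors. For $\xi\in\H_+$ we have
\[
\|T_-(t)\xi-\xi\|=\|T_-(\lambda^{-2n}t)\xi-\xi\|\to0,
\]
so $T_-$ is trivial on $\H_+$. In analogy with \cite{Rehren} we define
\begin{align*}
\B(I)&=\A(I\times J)\cap\{Z,T_-(\RR)\}',\\
\B(p,\infty)&=\M(p,c)\cap\{Z,T_-(\RR)\}',\qquad
\B(-\infty,q)=\M(q,c)'\cap\{Z,T_-(\RR)\}'.
\end{align*}
These algebras do not depend on $J$ and $c$, because $Z$ and $T_-$ can move any $J$ into
any other. In particular, $\B(K)$ commutes with $\A(I\times J)$ for all $J$ if
$K\cap I=\emptyset$. Haag duality gives
\begin{equation}\label{dual}
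\B(p,\infty)\cap\B(-\infty,q)=\B(p,q).
\end{equation}

\begin{lemma}\label{mean}
Let $\N$ be one of the algebras $\A(I\times(0,c))$, $\M(p,0)$ or $\M(q,0)'$. For $x\in\N$ the
strong limit
\[
E(x)=\lim_{N\to\infty}\frac1N\sum_{n=1}^NZ^nxZ^{-n}
\]
exists. The map $E$ is a normal conditional expectation from $\N$ onto $\B(I)$, $\B(p,\infty)$
or $\B(-\infty,q)$, respectively, and $exe=E(x)e$.
\end{lemma}
\begin{proof}
The means lie in $\N$ and are bounded. On $\Omega$ they converge to $ex\Omega$ by the mean
ergodic theorem. Hence they converge on the dense set $\N'\Omega$, and $E(x)\in\N$.
The operators $E(x)$, $\Ad Z(E(x))$ and $\Ad T_-(t)(E(x))$ agree on $\Omega$ and lie in a common
algebra for which $\Omega$ is separating. So they are equal. The means have the same compression
to $\H_+$ as $x$, and $E(x)$ commutes with $e$, whence $exe=E(x)e$. This identity also shows
that $E$ is normal.
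\end{proof}

After a translation by $T_-$, we see that for every $x\in\A(I\times J)$ there is a unique
$E(x)\in\B(I)$ with $exe=E(x)e$.

\begin{proposition}\label{mobius}
The net $I\mapsto\B(I)|_{\H_+}$ extends to a M\"obius covariant net $\B_0$ on $S^1$. Its
half-line algebras are the restrictions of $\B(p,\infty)$ and $\B(-\infty,q)$. Its translations
and dilations are the restrictions of $T_+(t)$ and $\Delta^{-is/2\pi}$.
\end{proposition}
\begin{proof}
We have $\B(I)\Omega=e\A(I\times J)\Omega$, which is dense in $\H_+$. The net is local and
covariant under $T_+$ and $\Delta^{it}$, and the latter acts on intervals as
$\delta_{-2\pi t}$. Since $E$ is normal, the half-line algebras are generated by the algebras
of bounded intervals. By Theorem \ref{takesaki}, the modular group of $\B(0,\infty)|_{\H_+}$ is
the restriction of $\Delta^{it}$. Now apply Theorem \ref{glw}. The vacuum is unique, because a
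$T_+$-invariant vector in $\H_+$ is $T$-invariant.
\end{proof}

\subsection{Chiral partial translations}

For real numbers $p,q,a$ with $p<q$ and $p<q+a$, we put
\[
\T_a(p,q)=\B(p,\infty)\cap T_+(a)\B(-\infty,q).
\]

\begin{proposition}\label{system}
If $\A$ has partial translations, then the following hold.
\begin{itemize}
\item[(a)] $\T_0(p,q)=\B(p,q)$, $\ \T_a(p,q)^*=\T_{-a}(p,q+a)$, and
$\T_b(p,q+a)\T_a(p,q)\subset\T_{a+b}(p,q)$.
\item[(b)] $\T_a(p,q)$ increases with the interval $(p,q)$. An affine map $g$ with slope
$k>0$, implemented by $T_+$ and $\Delta^{it}$, carries it onto $\T_{ka}(gp,gq)$.
\item[(c)] Each $\T_a(p,q)$ contains a unitary.
\end{itemize}
\end{proposition}
\begin{proof}
Parts (a) and (b) follow from the definition and (\ref{dual}).

For (c), let $v\ne0$ be a partial translation by $(a,0)$, $a\neq0$. We may assume that
$v\in\M(0)$ and that $vy=\alpha_{(a,0)}(y)v$ on $\M(q,c)$, where $q$, $q+a$ and $c$ are
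positive. Since $v^*\Omega\ne0$, we can multiply $v$ on the right by an element of
$\A((0,q)\times(0,c))$ and assume that $\omega(v)\neq0$. For $n\ge0$, the operator
$Z^nvZ^{-n}$ satisfies the same relation on $\M(q,\lambda^{-2n}c)\supset\M(q,c)$. Therefore so
does $E(v)$. This means that $T_+(-a)E(v)\in\M(q,c)'$, and this operator commutes with $Z$ and
$T_-$. Thus $E(v)\in\T_a(0,q)$, and $E(v)\neq0$ because $\omega(E(v))=\omega(v)$.

By (a), the partial isometry $v_0$ in the polar decomposition of $E(v)$ lies in $\T_a(0,q)$. Its
initial and final projections lie in $\B(0,q)$ and $\B(0,q+a)$. These algebras are type III
factors or trivial, so they contain isometries $w_1$ and $w_2$ onto those projections.
Then $w_2^*v_0w_1\in\T_a(0,q)$ is unitary. By (b) and by taking adjoints, $\T_b(p',q')$ contains a
unitary whenever $|b|/(q'-p')$ is small. Products of such unitaries give all remaining cases.
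\end{proof}

\section{Diffeomorphism covariance of the chiral components}\label{diffeo}

We assume that $\A$ has partial translations, and restrict all operators to $\H_+$. We keep the
symbol $\T_a(p,q)$, and write $\alpha_b=\Ad e^{ibP}$ with $P=P_+|_{\H_+}$. Only the M\"obius
covariance of $\B_0$ and Proposition \ref{system} are used in this section.

For a unitary $u\in\T_a(p,q)$ we put
\[
\theta_a=\Ad u:\ \B_0((p,q)')\to\B_0((p,q+a)'),
\]
where $(p,q)'$ is the complementary interval, which contains $\infty$. By
Proposition \ref{system}(a), $\Ad u$ maps $\B_0(p,q)$ onto $\B_0(p,q+a)$, so $\theta_a$ is an
isomorphism. For any $v\in\T_a(p,q)$ we have $u^*v\in\B_0(p,q)$, hence
\begin{equation}\label{inter}
vX=\theta_a(X)v\qquad\mbox{for }X\in\B_0((p,q)').
\end{equation}
In particular, $\theta_a$ is independent of $u$ and compatible with changes of $(p,q)$. We have
$\theta_b\theta_a=\theta_{a+b}$. The map $\theta_a$ is the identity on $\B_0(-\infty,p)$ and
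equals $\alpha_a$ on $\B_0(q,\infty)$. Thus it represents the germ $k_a$ at $\infty$ which is the
identity near $-\infty$ and $\tau_a$ near $+\infty$.

\subsection{Differentiability of the vacuum}

So far we do not even know that $\theta_a$ is continuous in $a$. We derive differentiability from
an infrared estimate, in the spirit of the algebraic Goldstone theorem \cite{BDLR}.

\begin{lemma}\label{infrared}
Let $v\in\T_1(p,q)$, and let $\nu_1,\nu_2$ be the spectral measures of $P$ in the vectors
$v\Omega$ and $v^*\Omega$. Then for $0<s\le1$ and $j=1,2$,
\[
\int_{k>0}\frac{s^2}{k(s^2+k^2)}\,d\nu_j(k)\le Cs.
\]
\end{lemma}
\begin{proof}
For $b\ge d:=q-p$ we have $\alpha_b(v^*)\in\B_0(q,\infty)$, so
$v\alpha_b(v^*)=\alpha_{b+1}(v^*)v$. Applying $\omega$ gives
$\int e^{ibk}d\nu_2=\int e^{-i(b+1)k}d\nu_1$. By taking imaginary parts, we see that the
bounded function
\[
S(b)=\int\sin(bk)\,d\nu_1(k)+1_{\{b>1\}}\int\sin((b-1)k)\,d\nu_2(k),\qquad b>0,
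\]
vanishes for $b\ge d+1$. Its Laplace transform $R$ is therefore bounded and Lipschitz on
$[0,\infty)$. For $s>0$ it equals
\[
R(s)=L_1(s)+e^{-s}L_2(s),\qquad L_j(s):=\int_{k>0}\frac{k}{s^2+k^2}\,d\nu_j(k).
\]
By monotone convergence $L_j(0)<\infty$, and this identity holds at $s=0$ as well. Hence
\[
\bigl(L_1(0)-L_1(s)\bigr)+e^{-s}\bigl(L_2(0)-L_2(s)\bigr)
=R(0)-R(s)-(1-e^{-s})L_2(0)\le C's.
\]
The two differences on the left are the nonnegative integrals in the statement.
\end{proof}

Let $\D(R)=\B_0((-R,R)')$.

\begin{lemma}\label{derivative}
For each $R>0$ there is a normal functional $\ell$ such that
$\|\omega\theta_a-\omega-a\ell\|_{\D(R)}=o(a)$ as $a\to0$.
\end{lemma}
\begin{proof}
By dilation covariance it suffices to treat $R=3$. By Proposition \ref{system} and the
Reeh-Schlieder property, there is $v\in\T_1(0,1)$ with $\omega(v)=1$. Take a real smooth function
$g$ supported in $[-\frac12,\frac12]$ with integral one, and put
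\[
w_\e=\int g(b)\,\alpha_b\bigl(\Ad U_0(\delta_{\log\e})(v)\bigr)\,db,\qquad
\xi_\e=w_\e\Omega-\Omega,\qquad\xi'_\e=w_\e^*\Omega-\Omega.
\]
Since $|\hat g(t)|^2\le C/(t(1+t^2))$ for $t>0$, Lemma \ref{infrared} gives
\[
\|\xi_\e\|^2=\int_{k>0}|\hat g(k/\e)|^2\,d\nu_1(k)\le C\e^2,
\]
and likewise $\|\xi_\e'\|^2\le C\e^2$. For small $\e>0$, the operator $w_\e$ is an average of
elements of $\T_\e(-1,1)$. So (\ref{inter}) yields, for $X\in\D(1)$,
\begin{equation}\label{ward}
\omega(\theta_\e X)-\omega(X)=\<\xi'_\e,X\Omega\>-\<\theta_\e(X^*)\Omega,\xi_\e\>.
\end{equation}
In particular, $\|\omega\theta_\e-\omega\|_{\D(1)}\le C\e$.

Elements $x,x'\in\B_0(-2,-1)$ are fixed by $\theta_\e$ and commute with $\D(2)$ and
$\theta_\e\D(2)$. Thus, for $X\in\D(2)$,
\begin{equation}\label{transfer}
\<x\Omega,(\theta_\e X-X)x'\Omega\>=(\omega\theta_\e-\omega)(x^*x'X).
\end{equation}
By the Reeh-Schlieder property, $\|\f\theta_\e-\f\|_{\D(2)}\to0$ for every normal functional
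$\f$ on $B(\H_+)$. It follows that $\theta_\e(X^*)\Omega\to X^*\Omega$ in norm for $X\in\D(2)$.

Choose $\e_n\downarrow0$ such that $\xi_{\e_n}/\e_n\to\eta$ and $\xi'_{\e_n}/\e_n\to\eta'$
weakly. By (\ref{ward}),
\[
\e_n^{-1}\bigl(\omega(\theta_{\e_n}X)-\omega(X)\bigr)\to
\ell(X):=\<\eta',X\Omega\>-\<X^*\Omega,\eta\>,\qquad X\in\D(2).
\]
For $X\in\D(3)$ and $|a|<1$ we have $\theta_aX\in\D(2)$. By the group law, the function
$a\mapsto\omega(\theta_aX)$ is Lipschitz, and its derivative is $\ell(\theta_aX)$ wherever it
exists. Therefore $\omega\theta_a-\omega=\int_0^a\ell\theta_s\,ds$ on $\D(3)$. Finally,
$\|\ell\theta_s-\ell\|_{\D(3)}\to0$ as $s\to0$. For $s>0$ this was shown above, and for $s<0$ we
use $\ell\theta_s-\ell=(\ell-\ell\theta_{-s})\theta_s$.
\end{proof}

\subsection{Piecewise M\"obius maps}

Following \cite{Weiner}, we pass through {\bf piecewise M\"obius maps}. By this we mean
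orientation preserving $C^1$ embeddings of a closed interval $\bar K$ into $S^1$ which are
M\"obius on each of finitely many subintervals. When $K$ and $\zeta K$ are bounded in $\RR$, a
$C^1$ map $\zeta$ is of this type exactly if $(\zeta')^{-1/2}$ is piecewise linear. In this case
we put
\[
d(\zeta)=\sup\bigl(|\zeta-\id|+|\zeta'-1|+|\zeta''|\bigr).
\]
We denote by $s(\zeta)$ half the sum of the absolute values of the jumps of $\zeta''/\zeta'$.
The basic examples are
\[
h_{p,a}(x)=\begin{cases}p+\dfrac{x-p}{1-a(x-p)}&x\le p,\\ x&x\ge p.\end{cases}
\]
The M\"obius map $x\mapsto-1/(x-p)$ conjugates $h_{p,a}$ to $k_a$. Conjugating $\theta_a$
accordingly, we get an isomorphism $\theta_{p,a}:\B_0(K)\to\B_0(h_{p,a}K)$ for every bounded
interval $K\ni p$ on whose closure $h_{p,a}$ has no pole.

Let $\zeta$ be a piecewise M\"obius map on $[-1,1]$ with small $d(\zeta)$, and with breakpoints
$p_1>\dots>p_n$. Then
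\begin{equation}\label{factor}
\zeta=g\,h_{p_1,a_1}\cdots h_{p_n,a_n},
\end{equation}
where $g$ is the rightmost M\"obius piece of $\zeta$, and $\zeta''/\zeta'$ drops by $2a_j$ at
$p_j$. All M\"obius pieces of $\zeta$ are within $O(d(\zeta))$ of the identity, since their
$2$-jets are. Each tail $h_{p_j,a_j}\cdots h_{p_n,a_n}$ is piecewise a quotient of two such
pieces. Hence it is within $O(d(\zeta))$ of the identity on $[-6,6]$. Between breakpoints,
$N=\zeta''/\zeta'$ satisfies $N'=N^2/2$. Therefore
\begin{equation}\label{sums}
a_i+a_{i+1}+\dots+a_j=O(d(\zeta))\qquad\mbox{uniformly in }i\le j.
\end{equation}

\begin{proposition}\label{piecewise}
There is a unique family of isomorphisms $\theta_\zeta:\B_0(K)\to\B_0(\zeta K)$, indexed by the
piecewise M\"obius maps, which is compatible with restriction and composition and satisfies
$\theta_g=\Ad U_0(g)$ for M\"obius $g$ and $\theta_{k_a}=\theta_a$.
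\end{proposition}
\begin{proof}
Near any point $x$ we can write $\zeta=g_2k_ag_1$, with M\"obius maps $g_1,g_2$ and
$g_1x=\infty$. On small intervals around $x$ we put
$\theta_\zeta=\Ad U_0(g_2)\,\theta_a\,\Ad U_0(g_1)$. Two such factorizations differ by an affine
conjugation of $k_a$. So this is well defined by Proposition \ref{system}(b). The properties of
$\theta_a$ show that these local isomorphisms are compatible with restriction and composition.
By additivity they have at most one normal extension to $\B_0(K)$, and the extensions inherit
both compatibilities.

For existence, we may use M\"obius charts in which $K$ and $\zeta K$ are bounded. If $d(\zeta)$
is small, we rescale and compose the isomorphisms of the factors in (\ref{factor}). In general,
the formula $(\zeta_t')^{-1/2}=1-t+t(\zeta')^{-1/2}$ defines a path of piecewise M\"obius maps
from a translation to $\zeta$. Then $\zeta$ is a translation followed by finitely many maps
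$\zeta_{t'}\zeta_t^{-1}$ with $d(\zeta_{t'}\zeta_t^{-1})$ small.
\end{proof}

\begin{lemma}\label{continuity}
Let $\zeta_m$ be piecewise M\"obius maps on a bounded closed interval $\bar K$, with
$d(\zeta_m)\to0$ and $s(\zeta_m)\le S$. Then $\|\f\theta_{\zeta_m}-\f\|_{\B_0(K)}\to0$ for every
normal functional $\f$ on $B(\H_+)$.
\end{lemma}
\begin{proof}
We may assume that $K=(-1,1)$, and that $g=\id$ in (\ref{factor}), since $g\to\id$. Write
$\|\cdot\|_j$ for the norm of a functional on $\B_0(-j,j)$. Below, $\kappa$ denotes a product
$h_{p_1,a_1}\cdots h_{p_n,a_n}$ with $1>p_1>\dots>p_n>-1$, and $\kappa_j$ denotes the product of
the factors after the $j$-th. Such maps are the identity on $[1,\infty)$. As in (\ref{transfer}),
now with $x,x'\in\B_0(j,j+1)$, we obtain
\begin{equation}\label{transfer2}
\|\omega\theta_\kappa-\omega\|_{j+1}\to0\quad\Longrightarrow\quad
\|\f\theta_\kappa-\f\|_j\to0\ \mbox{ for all normal }\f.
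\end{equation}
By Lemma \ref{derivative} and covariance, there are normal functionals $\ell_p$, depending
norm-continuously on $p\in[-1,1]$, such that
$\|\omega\theta_{p,a}-\omega-a\ell_p\|_6=o(a)$ uniformly in $p$. We use the identity
\begin{equation}\label{telescope}
\omega\theta_\kappa-\omega=\sum_j(\omega\theta_{p_j,a_j}-\omega)\,\theta_{\kappa_j}.
\end{equation}

First let $s(\kappa)\le\eta$ with $\eta$ small. Then each $\kappa_j$ maps $(-5,5)$ into $(-6,6)$,
so $\|\omega\theta_\kappa-\omega\|_5\le C\eta$. By (\ref{transfer2}) and the compactness of
$\{\ell_p\}$, the norms $\|\ell_p\theta_\kappa-\ell_p\|_4$ tend to zero with $\eta$, uniformly in
$p$ and $\kappa$. Suppose in addition that $p_1-p_n\le\eta$. Then each term in (\ref{telescope})
equals $a_j\ell_{p_1}$ up to an error of norm at most $\epsilon(\eta)|a_j|$, where
$\epsilon(\eta)\to0$ as $\eta\to0$. Thus
\begin{equation}\label{block}
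\|\omega\theta_\kappa-\omega\|_4\le C\Bigl|\sum_ja_j\Bigr|+\epsilon(\eta)s(\kappa).
\end{equation}

Now fix $\eta$ and let $m$ be large. By (\ref{sums}), all $|a_j|$ of $\zeta_m$ are at most
$\eta/2$. We can then group the factors of $\zeta_m$ into at most $2(S+1)/\eta+1$ consecutive
blocks of the kind just considered. The tails of $\zeta_m$ map $(-3,3)$ into $(-4,4)$.
We apply (\ref{telescope}) to the blocks, and then (\ref{block}) and (\ref{sums}):
\[
\|\omega\theta_{\zeta_m}-\omega\|_3\le C\bigl(2(S+1)/\eta+1\bigr)d(\zeta_m)+\epsilon(\eta)S.
\]
Letting $m\to\infty$ and then $\eta\to0$, we conclude by (\ref{transfer2}).
\end{proof}

\subsection{Smooth diffeomorphisms}

\begin{proposition}\label{smooth}
For $\gamma\in\diffs$ there are isomorphisms $\theta_\gamma:\B_0(K)\to\B_0(\gamma K)$, compatible
with restriction and composition, such that $\theta_\gamma=\Ad U_0(g)$ on $\B_0(K)$ if $\gamma$
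agrees on $K$ with a M\"obius map $g$. If $\gamma_m\to\id$ in $\diffs$, then
$\theta_{\gamma_m}(x)\to x$ weakly for all $x\in\B_0(K)$.
\end{proposition}
\begin{proof}
Take an interval $L\supset\bar K$, and M\"obius charts in which $L$ and $\gamma L$ are bounded. We
say that piecewise M\"obius maps $\zeta_m$ on $\bar L$ approximate $\gamma$ if they converge to it
uniformly together with their first two derivatives, and $s(\zeta_m)$ is bounded. This notion does
not depend on the charts and is stable under composition. Such maps are obtained by piecewise
linear interpolation of $y=(\gamma')^{-1/2}$. For these, $s(\zeta_m)\le(\min y)^{-1}\int|y''|$.

Let $\zeta_m$ and $\tilde\zeta_m$ approximate $\gamma$. Then $\tilde\zeta_m\zeta_m^{-1}$
satisfies the hypotheses of Lemma \ref{continuity} on a fixed neighborhood $K_1$ of
$\gamma\bar K$. For large $m$,
\[
\|\f\theta_{\tilde\zeta_m}-\f\theta_{\zeta_m}\|_{\B_0(K)}
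\le\|\f\theta_{\tilde\zeta_m\zeta_m^{-1}}-\f\|_{\B_0(K_1)}\to0.
\]
Applying this to subsequences, we see that $\f\theta_{\zeta_m}$ converges in norm on $\B_0(K)$,
and that the limit does not depend on the approximants. The limits define a normal unital
completely positive map $\theta_\gamma$ on $\B_0(K)$. Its range lies in the algebra of every
neighborhood of $\gamma\bar K$. So it lies in $\B_0(\gamma K)$, by duality and additivity.

Norm convergence gives $\theta_\gamma\theta_{\gamma'}=\theta_{\gamma\gamma'}$. Thus
$\theta_\gamma$ has a completely positive inverse, and is a $*$-isomorphism. If $\gamma=g$ on $K$,
then $\theta_\gamma=\Ad U_0(g)$ on relatively compact subintervals of $K$, and hence on
$\B_0(K)$.

Finally, let $\gamma_m\to\id$ and let $\f$ be normal. Choose interpolating approximants $\zeta_m$
of $\gamma_m$ so fine that $d(\zeta_m)\to0$ and
$\|\f\theta_{\zeta_m}-\f\theta_{\gamma_m}\|_{\B_0(K)}\le1/m$. Since $s(\zeta_m)$ is bounded,
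Lemma \ref{continuity} applies.
\end{proof}

\begin{theorem}\label{chiral-conformal}
The net $\B_0$ is diffeomorphism covariant.
\end{theorem}
\begin{proof}
Let $\Gamma$ be the group of those $\gamma$ for which one unitary $V(\gamma)$ implements
$\theta_\gamma$ on all $\B_0(K)$. Let $\gamma_1,\gamma_2$ be supported in an interval $I$, and put
$\rho_j=\theta_{\gamma_j}$. We show that their commutator is in $\Gamma$, by the usual argument
for localized automorphisms.

Choose intervals $L\Subset L_1$ and $I_1\Subset I_2$ with $L_1\cap I=\emptyset$ and
$I\cup L_1\subset I_1$. The automorphism $\rho_1$ of $\B_0(L')$ is implemented by a unitary $w^*$,
since $\Omega$ is cyclic and separating. It is trivial on $\B_0(I_1')$, so $w\in\B_0(I_1)$.
The map $\tilde\rho_1=\Ad w\circ\rho_1$ is trivial on $\B_0(L')$, and by duality it maps
$\B_0(L_1)$ into itself. The map $\rho_2$ preserves $\B_0(L')$ and is trivial on $\B_0(L_1)$.
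By additivity, $\tilde\rho_1$ and $\rho_2$ commute on $\B_0(I_2)$. Hence
\[
\rho_1\rho_2\rho_1^{-1}\rho_2^{-1}=\Ad\bigl(w^*\rho_2(w)\bigr)
\]
on $\B_0(I_2)$. Both sides are trivial on $\B_0(I_1')$, so by additivity they agree on every
$\B_0(K)$. These commutators generate a nontrivial normal subgroup of $\diffs$. Since $\diffs$ is
simple \cite{Thurston}, we get $\Gamma=\diffs$.

By irreducibility $V(\gamma)$ is unique up to a phase, so $V$ is a projective representation
which extends $U_0$. Suppose that $\gamma_m\to\id$ and that $V(\gamma_m)\to W$ in the projective
unitary group. By Proposition \ref{smooth}, $W$ commutes with every $\B_0(K)$, so it is a scalar.
Thus $V$ is a homomorphism between Polish groups with closed graph, and is continuous.
\end{proof}

\section{Conformal covariance of the full net}\label{full}

We keep the assumptions of Section \ref{diffeo} and return to the Hilbert space $\H$. For a
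bounded interval $I$ let $\mathfrak A(I)=\bigcup_J\A(I\times J)$.

\begin{lemma}\label{lift}
There is a locally normal representation $\pi$ of $\B_0$ on $\H$ such that $\pi_K(\B_0(K))$
commutes with $\mathfrak A(I)$ whenever $K\cap I=\emptyset$, and $\pi_K(X)|_{\H_+}=X$.
For $K\subset\RR$ we have $\pi_K(\B_0(K))=\B(K)$.
\end{lemma}
\begin{proof}
For $X\in\B_0(I')=\B_0(I)'$ define
\[
\pi(X)x\xi=xX\xi,\qquad x\in\mathfrak A(I),\ \xi\in\H_+.
\]
Since $ex^*x'e=E(x^*x')e$, and $E(x^*x')|_{\H_+}\in\B_0(I)$ commutes with $X$, we have
\[
\Bigl\|\sum_kx_kX\xi_k\Bigr\|^2=\sum_{k,l}\<X\xi_k,E(x_k^*x_l)X\xi_l\>
\le\|X\|^2\Bigl\|\sum_kx_k\xi_k\Bigr\|^2.
\]
So $\pi$ is a normal representation of $\B_0(I')$. The operator $\pi(X)$ is the only element of
$\mathfrak A(I)'$ which sends $\Omega$ to $X\Omega$.

Given $K$, we define $\pi_K$ by choosing any bounded $I$ disjoint from $K$. If $K\subset\RR$,
uniqueness shows that $\pi_K$ is the inverse of the restriction map $\B(K)\to\B_0(K)$, whatever
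$I$ is. If $\infty\in K$, any two choices of $I$ are contained in a third. Hence $\pi_K$ is well
defined and compatible with inclusions.
\end{proof}

Let $U_+=U_\pi$ be given by Theorems \ref{chiral-conformal} and \ref{dfk}. On the universal cover
of the M\"obius group we choose the phases so that it is a unitary representation. It then fixes
$\Omega$, because $\pi$ restricts to the vacuum representation on $\H_+$.

\begin{lemma}\label{momentum}
It holds that $U_+(\tau_a)=T_+(a)$.
\end{lemma}
\begin{proof}
Let $\R$ be the von Neumann algebra generated by $\pi$. For a unitary $u\in\T_a(p,q)$ we have
$T_+(a)=u\,(T_+(-a)u)^*\in\R$. By the uniqueness in Lemma \ref{lift}, $T_+(a)$ and
$\Delta^{-is/2\pi}$ act on $\R$ in the same way as $U_+(\tau_a)$ and $U_+(\delta_s)$. Therefore
$z(a)=T_+(a)U_+(\tau_a)^*$ is central in $\R$, and
\[
z(e^sa)=\Ad U_+(\delta_s)(z(a))=z(a).
\]
Letting $s\to-\infty$ gives $z(a)=1$.
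\end{proof}

\begin{lemma}\label{geometric}
If $\gamma\in\udiff$ and $\gamma(\bar I)\subset\RR$, then $\Ad U_+(\gamma)$ maps $\A(I\times J)$
onto $\A(\gamma I\times J)$. It acts trivially there if $\gamma|_I=\id$.
\end{lemma}
\begin{proof}
If $\gamma|_I=\id$, then $U_+(\gamma)\in\pi_{I'}(\B_0(I'))$, which commutes with
$\mathfrak A(I)$.

In general let $I=(a,b)$ and $J=(c,c')$. Take $p<a$ and $p'<\gamma(a)$, and put $t=p'-p$.
There is $\kappa\in\diffc$, supported in $(p,\infty)$, with $\tau_t\kappa=\gamma$ on $I$.
We have $U_+(\kappa)\in\B(p,\infty)\subset\M(p,c)$. By the first paragraph and
Lemma \ref{momentum},
\[
\Ad U_+(\gamma)(\A(I\times J))=\Ad\bigl(T_+(t)U_+(\kappa)\bigr)(\A(I\times J))\subset\M(p',c).
\]
As $p'\uparrow\gamma(a)$, the continuity of translations shows that the left-hand side lies in
$\M(\gamma(a),c)$. In the same way it lies in $\M(\gamma(b),c')'$. By Haag duality it lies in
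$\A(\gamma I\times J)$. Equality follows by considering $\gamma^{-1}$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
A discretely scale invariant Haag dual net on $\RR^2$ is conformal if and only if it has partial
translations.
\end{theorem}
\begin{proof}
Necessity is Proposition \ref{necessary}. For sufficiency, we have constructed $U_+$, and the
reflected net gives $U_-$. It remains to show that they commute. The group $\udiff$ is generated
by $\diffc$ and the M\"obius transformations close to the identity.

For $\gamma\in\diffc$, the operator $U_+(\gamma)$ lies in $\A(I\times J)$ for some $I$ and all
$J$. By Lemma \ref{geometric} for $U_-$, it commutes with $U_-(\kappa)$ whenever $\kappa$ is the
identity on some interval. Such $\kappa$ generate $\udiff$. So $U_+(\diffc)$ commutes with $U_-$,
and symmetrically $U_-(\diffc)$ commutes with $U_+$.

Now fix $I\times J$, and let $g,g'$ be M\"obius transformations close to the identity. On
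$\mathfrak A(I)$ the map $\Ad U_+(g)$ agrees with $\Ad U_+(\gamma)$ for some $\gamma\in\diffc$.
Hence $U_+(g)U_-(g')$ and $U_-(g')U_+(g)$ act in the same way on $\A(I\times J)$. Both fix the
cyclic vector $\Omega$, so they are equal.
\end{proof}

Together with Theorem \ref{partial}, this gives the following.

\begin{corollary}\label{no-cycles}
Let $\A$ be a split Haag dual net on $\RR^2$ with finite two-interval index. If $\A$ is invariant
under one nontrivial dilation, then it is conformal. In particular, it is covariant under the
continuous dilation group $U_+(\delta_s)U_-(\delta_s)$.
\end{corollary}

\begin{remark}
The net $\B_0$ contains the Virasoro subnet generated by $V$, whose field is the stress-energy
tensor \cite{Carpi,CW}. By Lemma \ref{momentum}, its charge is the full momentum $P_+$. So the
central charge is positive unless $P_+=0$, and the same holds for $P_-$.
The given operator $D$ need not equal $U_+(\delta_{\log\lambda})U_-(\delta_{\log\lambda})$.
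The two differ by a unitary which fixes $\Omega$ and preserves each $\A(O)$.
\end{remark}

\begin{remark}
A completely rational M\"obius covariant net $\mathcal C$ on $S^1$ satisfies the hypotheses of
Corollary \ref{no-cycles} if we put $\A(I\times J)=\mathcal C(I)$ and $P_-=0$. Then $Z=1$ and
$\B_0=\mathcal C$. The diffeomorphism covariance expected in \cite{Weiner} is thus a special case.
\end{remark}

\section{Concluding remarks}\label{concluding}

We have shown that one integrated form of Noether's theorem, the existence of partial
translations, is exactly what separates conformal nets from the other discretely scale invariant
Haag dual nets. The conditional expectation onto the chiral component takes the place of the
usual proof that the stress-energy tensor is traceless.

The split property cannot be dropped from Corollary \ref{no-cycles}. Consider the tensor product
of the free scalar fields with masses $\lambda^n$, $n\in\mathbb Z$. It satisfies Haag duality for
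one and for two double cones \cite{Araki}, and the shift of the factors implements the dilation by
$\lambda$. Its mass operator has nonzero eigenvalues, so it has no continuous dilation symmetry.
This is a genuine limit cycle, and by Theorem \ref{main} it has no partial translations. Even
M\"obius covariance does not replace the split property, as the infinite tensor products in
\cite{CW} show.

Finite index is not necessary. It enters only through Lemma \ref{expect}, and the proof of
Theorem \ref{partial} works unchanged if the expectations there are replaced by faithful normal
semifinite operator-valued weights. We have not decided whether the split property and Haag
duality alone imply the existence of partial translations. By Theorem \ref{main}, this is
equivalent, for discretely scale invariant nets, to asking whether they imply conformal
covariance.

\appendix
\section{Facts on modular groups and conditional expectations}

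The following are due to Takesaki, Connes and Haagerup; see \cite[Chapters VIII and IX]{Takesaki}.

\begin{theorem}\label{takesaki}
Let $\N\subset\P$ be an inclusion of von Neumann algebras.
\begin{itemize}
\item Let $\f$ be a faithful normal state on $\P$. There is a $\f$-preserving normal conditional
expectation onto $\N$ if and only if $\N$ is invariant under $\sigma^\f_t$. In this case
$\sigma^\f_t|_\N$ is the modular group of $\f|_\N$.
\item If $E:\P\to\N$ is a faithful normal semifinite operator-valued weight and $\psi$ is a
faithful normal state on $\N$, then $\sigma_t^{\psi\circ E}|_\N=\sigma^\psi_t$.
\item For faithful normal semifinite weights $\f,\psi$ on $\P$ there are unitaries $u_t\in\P$, the
Connes cocycle, with $\sigma_t^\psi=\Ad u_t\circ\sigma_t^\f$.
\end{itemize}
\end{theorem}

The next lemma is well known; we include the short proof.

\begin{lemma}\label{normal}
Let $E:\P\to\N$ be a conditional expectation, not assumed to be normal, with $E(x)\ge\mu^{-1}x$
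for $x\ge0$. Then there is a faithful normal conditional expectation from $\P$ onto $\N$.
\end{lemma}
\begin{proof}
The normal part $F$ of $E$ is a completely positive $\N$-bimodule map into $\N$. For a vector
$\xi$, the functional $\<\xi,E(\cdot)\xi\>$ dominates the normal functional
$\mu^{-1}\<\xi,\cdot\,\xi\>$, and so does its normal part. Thus $F(x)\ge\mu^{-1}x$ for $x\ge0$.
In particular, $F(1)$ is an invertible central element of $\N$, and $F(1)^{-1}F$ is the required
expectation.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Araki} H. Araki, Von Neumann algebras of local observables for free scalar field,
J. Math. Phys. 5 (1964).
\bibitem{BCKLM} V. Benedetti, H. Casini, Y. Kawahigashi, R. Longo, J. M. Mag\'an, Modular
invariance as completeness, Phys. Rev. D 110 (2024), 125004.
\bibitem{BCM} V. Benedetti, H. Casini, J. M. Mag\'an, Generalized symmetries and Noether's theorem
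in QFT, arXiv:2205.03412.
\bibitem{Borchers} H.-J. Borchers, The CPT-theorem in two-dimensional theories of local
observables, Commun. Math. Phys. 143 (1992).
\bibitem{Buchholz} D. Buchholz, Collision theory for waves in two dimensions and a characterization
of models with trivial S-matrix, Commun. Math. Phys. 45 (1975).
\bibitem{BDL} D. Buchholz, S. Doplicher, R. Longo, On Noether's theorem in quantum field theory,
Ann. Physics 170 (1986).
\bibitem{BDLR} D. Buchholz, S. Doplicher, R. Longo, J. E. Roberts, A new look at Goldstone's
theorem, Rev. Math. Phys., special issue (1992).
\bibitem{BF} D. Buchholz, K. Fredenhagen, Dilations and interaction, J. Math. Phys. 18 (1977).
\bibitem{Carpi} S. Carpi, On the representation theory of Virasoro nets, Commun. Math. Phys. 244
(2004).
\bibitem{CW} S. Carpi, M. Weiner, On the uniqueness of diffeomorphism symmetry in conformal field
theory, Commun. Math. Phys. 258 (2005).
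\bibitem{DFK} C. D'Antoni, K. Fredenhagen, S. K\"oster, Implementation of conformal covariance by
diffeomorphism symmetry, Lett. Math. Phys. 67 (2004).
\bibitem{FJ} K. Fredenhagen, M. J\"or\ss, Conformal Haag-Kastler nets, pointlike localized fields
and the existence of operator product expansions, Commun. Math. Phys. 176 (1996).
\bibitem{GF} F. Gabbiani, J. Fr\"ohlich, Operator algebras and conformal field theory, Commun.
Math. Phys. 155 (1993).
\bibitem{GW} R. Goodman, N. Wallach, Projective unitary positive-energy representations of
${\rm Diff}(S^1)$, J. Funct. Anal. 63 (1985).
\bibitem{Gui} B. Gui, Categorical extensions of conformal nets, Commun. Math. Phys. 383 (2021).
\bibitem{GLW} D. Guido, R. Longo, H.-W. Wiesbrock, Extensions of conformal nets and superselection
structures, Commun. Math. Phys. 192 (1998).
\bibitem{HO} D. Harlow, H. Ooguri, Symmetries in quantum field theory and quantum gravity,
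arXiv:1810.05338.
\bibitem{Henriques} A. Henriques, Loop groups and diffeomorphism groups of the circle as colimits,
Commun. Math. Phys. 366 (2019).
\bibitem{KL} Y. Kawahigashi, R. Longo, Classification of two-dimensional local conformal nets with
$c<1$ and 2-cohomology vanishing for tensor categories, Commun. Math. Phys. 244 (2004).
\bibitem{KLM} Y. Kawahigashi, R. Longo, M. M\"uger, Multi-interval subfactors and modularity of
representations in conformal field theory, Commun. Math. Phys. 219 (2001).
\bibitem{Koester} S. K\"oster, Absence of stress energy tensor in CFT$_2$ models,
arXiv:math-ph/0303053.
\bibitem{LM} M. L\"uscher, G. Mack, The energy momentum tensor of critical quantum field theories
in $1+1$ dimensions, unpublished manuscript (1976).
\bibitem{MT} V. Morinelli, Y. Tanimoto, Scale and M\"obius covariance in two-dimensional
Haag-Kastler net, Commun. Math. Phys. 371 (2019).
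\bibitem{Nak15} Y. Nakayama, Scale invariance vs conformal invariance, Phys. Rep. 569 (2015).
\bibitem{Nak26} Y. Nakayama, Lecture notes on OpenAI paper ``Scale and conformal symmetry in
four-dimensional operational quantum field theory'', arXiv:2611.39283.
\bibitem{OpenAI} OpenAI, Scale and conformal symmetry in four-dimensional operational quantum field
theory, preprint (2026).
\bibitem{Pol} J. Polchinski, Scale and conformal invariance in quantum field theory, Nucl. Phys. B
303 (1988).
\bibitem{Rehren} K.-H. Rehren, Chiral observables and modular invariants, Commun. Math. Phys. 208
(2000).
\bibitem{Takesaki} M. Takesaki, Theory of Operator Algebras II, Springer (2003).
\bibitem{Tanimoto} Y. Tanimoto, Noninteraction of waves in two-dimensional conformal field theory,
Commun. Math. Phys. 314 (2012).
\bibitem{Thurston} W. Thurston, Foliations and groups of diffeomorphisms, Bull. Amer. Math. Soc. 80
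(1974).
\bibitem{Weiner} M. Weiner, Conformal covariance and related properties of chiral QFT, Ph.D.
thesis, arXiv:math/0703336.
\bibitem{Wilson} K. G. Wilson, Renormalization group and strong interactions, Phys. Rev. D 3 (1971).
\bibitem{Zam} A. B. Zamolodchikov, ``Irreversibility'' of the flux of the renormalization group in
a 2D field theory, JETP Lett. 43 (1986).
\end{thebibliography}

\end{document}
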